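\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\phi{\varphi}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathcal F}}
\def\M{{\mathcal M}}
\def\D{{\mathcal D}}
\def\Pol{{\mathcal P}}
\def\Sh{{\mathcal S}}
\def\CE{{\mathcal{CE}}}
\def\crit{{\mathcal Cr}}
\def\sm{\setminus}
\def\bd{\partial}
\newcommand{\dc}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

\title[Typical multimodal maps at all temperatures]{Absence of phase transitions and periodic ground states for typical multimodal maps}
\author{Claude}
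\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D35, 37D25, 37E05, 37F46}
\keywords{Equilibrium states, phase transitions, ergodic optimisation, Lyapunov exponents, interval maps}

\begin{document}

\begin{abstract}
We describe the thermodynamic formalism of the geometric potentials $-t\log|Df|$ for a typical interval map and every real $t$. For Lebesgue almost every quadratic map of the interval without an attracting cycle, the pressure function of the attractor is real analytic on the whole line and each $t$ has a unique equilibrium state. Moreover, the Lyapunov exponent has a unique minimising measure and a unique maximising measure, both are periodic, and the equilibrium states converge to them as $t\to\pm\infty$. The same holds for almost every Collet-Eckmann polynomial with real critical points, in any degree. The absence of phase transitions is also proved for almost every transversal Collet-Eckmann parameter in a smooth multimodal family with negative Schwarzian derivative.
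\end{abstract}

\maketitle

\section{Introduction}

For a transitive uniformly expanding Markov map, the potentials $-t\log|Df|$ select one invariant measure for each real $t$, and their pressure is an analytic function of $t$ \cite{Bow}. In the presence of critical points this remains true on an interval of values of $t$, but the pressure may have a singularity at an end of that interval. In this paper we determine the interval for typical maps, and we identify the limits of the equilibrium states at its ends.

Let $\F$ be the class of $C^\infty$ maps $f:I\to I$ of a compact interval which have negative Schwarzian derivative and whose critical set $\crit$ consists of finitely many non-degenerate interior points. We call $f\in\F$ \emph{Collet-Eckmann} if its periodic orbits are repelling and $|Df^n(f(c))|$ grows exponentially for every $c\in\crit$.

\begin{defi}
A \emph{cycle of intervals} for $f$ is a union $A$ of disjoint compact intervals $A_1,\dots,A_q$ which are cyclically permuted by $f$, and on each of which $f^q$ is topologically exact. Let $\M$ be the set of invariant probability measures on $A$. For $\mu\in\M$ we write $h(\mu)$ for the entropy and $\lambda(\mu):=\int\log|Df|\,d\mu$ for the Lyapunov exponent. The \emph{pressure function} of $A$ is
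$$p(t):=\sup\{h(\mu)-t\lambda(\mu):\mu\in\M\},$$
and a measure attaining the supremum is an \emph{equilibrium state}.
\end{defi}

When no critical orbit is finite, the cycles of intervals are just the transitive invariant finite unions of intervals. We let $\lambda_m$ and $\lambda_M$ be the infimum and the supremum of $\lambda(\mu)$ over $\M$, and call a measure \emph{minimising} or \emph{maximising} if it attains the corresponding value. Following Iommi and Todd \cite{IT}, we put
$$t^-:=\inf\{t:p(t)>-\lambda_Mt\},\qquad t^+:=\sup\{t:p(t)>-\lambda_mt\}.$$
They proved, for transitive maps without critical relations, that $t^-=-\infty$, that each $t<t^+$ has a unique equilibrium state, and that $p$ is $C^1$ on $(-\infty,t^+)$. Przytycki and Rivera-Letelier \cite{PR} showed that $p$ is real analytic on $(t^-,t^+)$ and that the equilibrium states are exponentially mixing, up to the period $q$. If $t^+$ is finite then $p$ is linear beyond $t^+$, so there is a phase transition.

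This leaves the question of when $t^+$ is finite. It is finite for unimodal maps which are not Collet-Eckmann \cite{NS}. Building on an example of Makarov and Smirnov \cite{MS}, Coronel and Rivera-Letelier \cite{CR1,CR2} showed that it can also be finite for a Collet-Eckmann quadratic map whose critical point is not even recurrent. Hence the exponential growth and slow recurrence known for typical critical orbits \cite{AM1,BGS} do not decide the question. The behaviour at zero temperature can be irregular too: there are quadratic-like maps whose equilibrium states diverge as $t\to\infty$ \cite{CR3}. We show that none of this happens for a typical map.

\begin{defi}
A cycle of intervals has \emph{no phase transitions} if $t^-=-\infty$ and $t^+=\infty$, the function $p$ is real analytic and strictly convex on $\R$, and every $t\in\R$ has a unique equilibrium state $\mu_t$. It has \emph{periodic ground states} if, in addition, there is a unique minimising measure $\mu_m$ and a unique maximising measure $\mu_M$, each is supported on a periodic orbit, and
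$$\lim_{t\to+\infty}\mu_t=\mu_m,\qquad \lim_{t\to-\infty}\mu_t=\mu_M$$
in the weak$^*$ topology.
\end{defi}

Our main result concerns the quadratic family $f_c(x)=x^2+c$.

\begin{maintheorem}\label{thm:quad}
For Lebesgue almost every $c\in[-2,1/4]$, either $f_c$ has an attracting periodic orbit, or it has a unique cycle of intervals, and this cycle has no phase transitions and has periodic ground states.
\end{maintheorem}

This is the case $d=2$ of a theorem on multimodal polynomials. Let $\Pol_d$ be the space of real polynomials $\pm x^d+a_{d-2}x^{d-2}+\dots+a_0$, with Lebesgue measure on the coefficients. Let $\CE_d\subset\Pol_d$ consist of those whose critical points are all real, have bounded orbits, and satisfy the Collet-Eckmann growth condition. This set has positive measure \cite{Ts,BGS}.

\begin{maintheorem}\label{thm:poly}
Let $d\ge2$. For almost every $f\in\CE_d$, every cycle of intervals of $f$ has no phase transitions and has periodic ground states.
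\end{maintheorem}

The first conclusion does not need analyticity. Let $(f_a)$ be a smooth one-parameter family in $\F$. As in \cite{Ts}, a Collet-Eckmann parameter $a$ is \emph{transversal} if
\begin{equation}\label{eq:transv}
\sum_{j=0}^\infty\frac{(\bd_af_a)(f_a^j(c))}{Df_a^j(f_a(c))}\ne0\quad\text{for every critical point $c$ of $f_a$.}
\end{equation}

\begin{maintheorem}\label{thm:smooth}
Let $(f_a)$ be a smooth family in $\F$. For almost every transversal Collet-Eckmann parameter $a$, every cycle of intervals of $f_a$ has no phase transitions. Moreover, minimising and maximising measures exist, and their supports avoid a neighbourhood of the critical set.
\end{maintheorem}

For maximising measures, whose uniqueness was left open in \cite[Section 10.2]{IT}, we need no growth condition and the exceptional set is much smaller.

\begin{maintheorem}\label{thm:max}
There is a set $Z\subset\R$ of Hausdorff dimension zero such that, if $c\notin Z$ and $f_c$ has a cycle of intervals, then this cycle carries a unique maximising measure. This measure is periodic, and it is the limit of $\mu_t$ as $t\to-\infty$.
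\end{maintheorem}

Hunt and Ott \cite{HO} conjectured that in a typical finite-dimensional family of optimisation problems over chaotic systems, the optimal measure is periodic for almost every parameter. Bousch \cite{Bou} proved this for the functions $\cos2\pi(x-\theta)$ over the doubling map. Periodicity is now known for generic Lipschitz functions over expanding maps \cite{Con}, and for prevalent functions and generic smooth families of functions over analytic expanding circle maps \cite{GSZ}; see also \cite{CLT,HHJL,HKL}. These general results rely on the freedom to perturb the function in an infinite-dimensional space. Theorems~\ref{thm:quad} and \ref{thm:poly} establish the prediction of Hunt and Ott for the Lyapunov exponent in the polynomial families themselves. Here the function is dictated by the map, and it is unbounded, so that even the existence of a minimising measure has to be proved.

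There are two main ideas. The first concerns the mechanism behind the examples in \cite{MS,CR1}. A periodic orbit which passes near a critical point $c$ and then follows its orbit for time $n$ can have multiplier about $|Df^n(f(c))|^{1/2}$. In those examples the exponents of these orbits approach $\lambda_m$ without attaining it. We show that for a typical parameter $\log|Df^n(f(c))|$ fluctuates like a random walk, and so falls far below its linear trend. This produces a gap between $\lambda_m$ and half the exponent of the critical value, and the gap keeps minimising sequences of measures away from the critical set.

The second idea concerns optimisation on a hyperbolic set. Here we follow the general plan of Gao, Shen and Zhang \cite{GSZ}: a non-periodic optimal measure has low complexity, and this forces an identity on the potential. We obtain the identity by applying a $\Q$-linear functional to the measure. The difficulty is that it could hold for all parameters at once. We exclude this by continuing it along loops in the complex parameter space, where its periods turn out to detect the measures of small clopen sets.

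The paper is organised as follows. Section~\ref{sec:prelim} collects estimates for a single map. In Section~\ref{sec:gap} we prove the gap for typical parameters, and in Section~\ref{sec:avoid} we deduce Theorem~\ref{thm:smooth}. Section~\ref{sec:monodromy} contains the analytic continuation arguments, which are applied to hyperbolic sets in Section~\ref{sec:periodic}. The remaining theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:remarks} contains some remarks.

\section{Preliminaries: Collet-Eckmann maps}\label{sec:prelim}

Throughout this section $f\in\F$ has only infinite critical orbits, and $A$ is a cycle of intervals. We extend $f$ slightly beyond $I$, keeping the Schwarzian derivative negative. We write $\dc{x}:=\min\{1,\dist(x,\crit)\}$. The number $L\ge2$ bounds the first and second derivatives of $f$, including those in the parameter when there is one. The constant $C$ may change from line to line. For the Koebe Lemma, Ma\~n\'e's Theorem and kneading theory we refer to \cite{dMvS}.

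By exactness, each point of $\bd A$ is the image of an interior point of $A$ under some iterate, so it lies on the orbit of a critical value. Therefore $\bd A$ contains no periodic point, and some iterate of $f$ maps a neighbourhood of $A$ into $A$. The periodic points in $A$ are repelling, since otherwise they would attract an interval of $A$. Also $\lambda_m\ge0$ by \cite{Prz}.

\begin{defi}
A \emph{Markov set} is a compact invariant set $\Lambda\subset\R$ on which $f$ is uniformly expanding, and on which the itinerary through the intervals of monotonicity (the \emph{laps}) conjugates $f$ to a transitive subshift of finite type.
\end{defi}

\begin{lema}\label{lem:markov}
If the support $K$ of an ergodic measure in $\M$ is disjoint from $\crit$, then it is contained in an infinite Markov set $\Lambda\subset A$.
\end{lema}

\begin{proof}
If $K$ is a periodic orbit, we first add to it a homoclinic orbit. This exists by exactness, and avoids $\crit$ because critical orbits are infinite. Thus $K$ is infinite and chain transitive, and $f(K)=K$. It is expanding by Ma\~n\'e's Theorem. A backward orbit in $K$ of a point of $\bd A$ would stay in the finite set $\bd A$, which contains no periodic point. So $K$ lies in the interior of $A$. Itineraries separate the points of $K$, by exactness. Consider the sequences all of whose words of length $n$ occur in $K$. They form a transitive subshift of finite type, and for large $n$ the Shadowing Lemma realises it as a Markov set close to $K$.
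\end{proof}

In the rest of this section $f$ is Collet-Eckmann. In particular no critical point lies on the orbit of a critical value. We use two known properties of $g=f^q:A_i\to A_i$, see \cite{RL,RS} and \cite[Theorem A]{PR}.

\begin{itemize}
\item[(CE1)] There are $r>0$ and $\rho<1$ such that, for every interval $J$ with $|J|\le r$, the components of $g^{-n}(J)$ have length at most $\rho^n$.
\item[(CE2)] There is an absolutely continuous $\mu\in\M$ whose density is bounded away from zero on $A$ and lies in $L^s$ for some $s>1$. For its normalised restriction to $A_i$, the covariance of $\phi$ and $\psi\circ g^n$ is at most $C\rho^n\|\phi\|_{\rm Lip}\|\psi\|_\infty$ in absolute value.
\end{itemize}
We write $\lambda:=\lambda(\mu)>0$ and $S_j:=\log|Df^j|-j\lambda$.

\begin{lema}\label{lem:closing}
\emph{(a)} If an interval $W$ with $|W|\le1$ meets $A$, and $m\ge C\log(2/|W|)$, then $f^m(W)$ contains a component of $A$.

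\emph{(b)} For every compact interval $W\subset A$ and every $n\ge0$,
$$\max_W|Df^n|\ge C^{-1}|f^n(W)|^Ce^{n\lambda_m}.$$
\end{lema}

\begin{proof}
The image of $W$ under a fixed iterate contains a subinterval of $A$ of length at least $C^{-1}|W|^C$. So (a) follows from (CE1) and exactness. For (b), part (a) gives $m\le C(1+\log^+(1/|f^n(W)|))$ with $f^{n+m}(W)\supset W$. Then $W$ contains a fixed point $x$ of $f^{n+m}$, and $L^m|Df^n(x)|\ge e^{(n+m)\lambda_m}\ge e^{n\lambda_m}$.
\end{proof}

Given $x\in A$, $1\le k\le n$ and a small $r>0$, let $W_k$ be the component of $f^{-k}(B(f^n(x),r))$ containing $f^{n-k}(x)$. By (a) and continuity there is $\rho<1$ such that, uniformly in $x$ and $n$,
\begin{equation}\label{eq:shrink}
|W_k|\le2\rho^k,\qquad\text{and}\qquad \sup_k|W_k|\to0\ \text{ as } r\to0.
\end{equation}

To control distortion we use the sums
$$\Delta_n(x):=\sum_{j=0}^{n-1}\frac{|Df^j(x)|}{\dc{f^j(x)}}.$$
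Since $|Df(y)/Df(x)-1|\le C|y-x|/\dc{x}$, induction on $j$ gives $\eta_0>0$ such that
\begin{equation}\label{eq:dist}
|y-x|\,\Delta_n(x)\le\eta_0\quad\Longrightarrow\quad e^{-1}\le\frac{Df^j(y)}{Df^j(x)}\le e\ \text{ for all } j\le n.
\end{equation}
We call $n$ a \emph{$K$-regular time} for $x$ if $\Delta_n(x)\le K|Df^n(x)|$. At such a time $f^n$ maps $B(x,\eta_0/\Delta_n(x))$ over $B(f^n(x),\eta_0/(eK))$ with bounded distortion. We call $x$ \emph{slowly recurrent} if its orbit avoids $\crit$ and
$$\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\sum_{j<n}\log^+\frac{\delta}{\dc{f^j(x)}}=0.$$
This implies $\dc{f^n(x)}=e^{-o(n)}$. By (CE2) and the Ergodic Theorem, almost every point of $A$ is slowly recurrent.

\begin{lema}\label{lem:regular}
If $x\in A$ is slowly recurrent and $\theta>0$, then for some $K$ the $K$-regular times for $x$ have lower density at least $1-\theta$.
\end{lema}

\begin{proof}
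For a given $j$, the inequality $\dc{f^j(x)}\ge\delta\rho^{(n-j)/2}$ fails for at most $2|\log\rho|^{-1}\log^+(\delta/\dc{f^j(x)})$ values of $n>j$. So for small $\delta$, the times $n$ at which it holds for all $j<n$ have lower density at least $1-\theta$. By \eqref{eq:shrink} there is $r=r(\delta)$ such that, at these times, no $W_k$ meets $\crit$. The Koebe Lemma gives $|Df^k(f^{n-k}(x))|\ge C^{-1}r\rho^{-k}$. Hence $\Delta_n(x)/|Df^n(x)|\le C(r\delta)^{-1}\sum_k\rho^{k/2}$.
\end{proof}

\begin{lema}\label{lem:fluct}
\emph{(a)} For all $m\ge1$ we have $\int_A\max_{j\le m}|S_j|\,dx\le C\sqrt m$.

\emph{(b)} Given $r,R>0$ there is $\gamma>0$ such that, for all large $m$ and every interval $J\subset A$ with $|J|\ge r$,
$$\big|\{x\in J: S_j(x)\le-R\sqrt m\ \text{ for all } j\in[m/2,m]\}\big|\ge\gamma.$$
\end{lema}

\begin{proof}
We use Gordin's martingale method, see \cite{HH}. Let $P$ be the transfer operator of $g$ on $A_i$ with respect to the normalised restriction of $\mu$. The function $\phi_T:=\max\{S_q,-T\}$ has Lipschitz norm at most $Ce^T$, and $\|S_q-\phi_T\|_2\le Ce^{-T/C}$. By (CE2), $P^n(\phi_T-\int\phi_T)$ has $L^1$ norm at most $Ce^T\rho^n$, and it is bounded by $C(1+T)$. Taking $T$ to be a small multiple of $n$, we see that $\|P^nS_q\|_2$ decays exponentially. With $\chi:=\sum_{n\ge1}P^nS_q\in L^2$ we get
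$$S_q=\psi+\chi\circ g-\chi,\qquad P\psi=0.$$
The functions $\psi\circ g^n$ are reverse martingale differences. Doob's inequality, together with $\max_{j\le m}|\chi\circ g^j|^2\le\sum_{j\le m}|\chi\circ g^j|^2$, gives $\|\max_{j\le m}|S_{qj}|\|_2\le C\sqrt m$. The intermediate times are controlled by $S_{j+1}\le S_j+\log L$. As the density of $\mu$ is bounded below, this proves (a).

We may assume that $A_1$ contains a critical point $c$. We claim that $\psi\ne0$ on $A_1$. Otherwise $S_{qn}=\chi\circ g^n-\chi$ almost everywhere. Choose a slowly recurrent point with positive exponent at which $\chi$ is approximately continuous. By Lemma~\ref{lem:regular}, for some $K$ it has infinitely many $K$-regular times divisible by $q$. Passing to a limit along them gives an open interval $B$ on which $\chi$ is essentially bounded. Take $N$ with $g^N(B)=A_1$. Then $\chi$ is essentially bounded near every point of $A_1$ which is not a critical value of $g^N$. This applies to $c$, and to $g^k(c)$ for some $k\ge1$. So $\log|Dg^k|$ is bounded near $c$, which is false.

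By the martingale invariance principle, the processes $s\mapsto S_{q\lfloor sm\rfloor}/\sqrt m$ on $A_1$ therefore converge in law to a non-degenerate Brownian motion. Hence the set
$$G_m:=\{x\in A_1:S_j(x)\le-(R+1)\sqrt m\ \text{ for all } j\in[m/3,m]\}$$
has $\mu$-measure, and thus Lebesgue measure, bounded below for large $m$. There is $k$, bounded in terms of $r$, with $f^k(J)=A_1$. The set $J\cap f^{-k}(G_m)$ has measure at least $L^{-k}|G_m|$, and $S_k\le k\log L$. This proves (b).
\end{proof}

\section{The critical exponent is more than twice the minimal exponent}\label{sec:gap}

In this section $(f_a)$ is a smooth family in $\F$. The sets and functions of the parameter which occur below are all Borel measurable.

\begin{prop}\label{prop:gap}
For almost every transversal Collet-Eckmann parameter $a$, the critical values of $f=f_a$ have infinite orbits and are slowly recurrent. Moreover, for every cycle of intervals $A$ and every $c\in\crit\cap A$,
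\begin{equation}\label{eq:gap}
\lim_{n\to\infty}\frac1n\log|Df^n(f(c))|=\lambda>2\lambda_m.
\end{equation}
\end{prop}

For analytic unimodal families the equality in \eqref{eq:gap} is due to Avila and Moreira \cite{AM2}. What matters here is the strict inequality.

Fix a critical point $c(a)$ depending smoothly on $a$, and write
$$\xi_n(a):=f_a^{n+1}(c(a)),\qquad D_n(a):=Df_a^n(\xi_0(a)).$$
By the chain rule $\xi_n'=D_nQ_n$, where $Q_n$ is the sum of the terms with $j\le n$ in \eqref{eq:transv}. We let $Q:=\lim Q_n$.

\begin{lema}\label{lem:slow}
For almost every transversal Collet-Eckmann parameter, the critical values have infinite orbits and are slowly recurrent.
\end{lema}

\begin{proof}
Let $a_0$ be a transversal Collet-Eckmann parameter, so that $|\xi_n'(a_0)|\to\infty$. If solutions of $\xi_n=\xi_{n+k}$ accumulated at $a_0$, then $\xi'_{n+jk}(a_0)$ would not depend on $j$. So only countably many of our parameters have a finite critical orbit.

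For the second assertion we use the following result of B.~Gao and Shen \cite[Reduced Main Theorem (i) and Lemma 2.1]{BGS}. After a smooth change of coordinates and a rescaling of the parameter, there is $C$ such that for each small $\eps$ at least half of the parameters in $[a_0-\eps,a_0+\eps]$ have this property: if $m$ of the points $f_a(c),\dots,f_a^n(c)$ lie within $\sqrt\eps$ of $\crit$, where $c\in\crit$, then
$$\sum_{j=1}^n\log^+\frac{\sqrt\eps}{\dc{f_a^j(c)}}\le Cm\quad\text{and}\quad|Df_a^n(f_a(c))|\ge C_\eps^{-1}\Lambda_\eps^m.$$
Here $\Lambda_\eps\to\infty$ as $\eps\to0$. The second inequality gives $\limsup m/n\le\log L/\log\Lambda_\eps$. So, for any $\gamma>0$, the point $a_0$ is not a density point of the set of parameters where the limit defining slow recurrence exceeds $\gamma$ for some critical value. The Lebesgue Density Theorem completes the proof.
\end{proof}

Consider the parameters given by Lemma~\ref{lem:slow} for which $c(a)$ belongs to a cycle of intervals $A_a$. Up to a null set, they are covered by countably many compact sets $E$ of such parameters with the following uniform properties. There are constants $\kappa,K,K',n_0>0$ and an interval $J_0$ such that, with $\theta:=\min\{1/10,\kappa/(20\log2L)\}$, for all $a\in E$:

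\begin{itemize}
\item[(U1)] $|Q|\ge1/K$ and $\sum_j|D_j|^{-1}\le K$, and for $n\ge n_0$ we have $|D_n|\ge e^{\kappa n}$ and $\dc{\xi_n}\ge e^{-\theta n}$.
\item[(U2)] Every interval $[N,(1+\theta)N]$ with $N\ge n_0$ contains a \emph{good time} for $a$. By this we mean a $K$-regular time $n\ge n_0$ for $\xi_0(a)$ with $B(\xi_n(a),1/K)\subset A_a$.
\item[(U3)] $J_0\subset A_a$, and Lemma~\ref{lem:fluct}(a) holds with constant $K$.
\item[(U4)] $\log|D_n(a)|\ge2n\lambda_m(a)-K'$ at every good time $n$.
\end{itemize}

To see this it is enough to find constants for each single parameter, and only (U2) and (U4) need comment. Some $\xi_j$ is interior to $A_a$, so for large $n$ the image of $B(\xi_0,\eta_0/\Delta_n(\xi_0))$ under $f^n$ lies in $A_a$. Hence (U2) follows from Lemma~\ref{lem:regular}. For (U4), let $W\subset A_a$ be an interval with endpoint $c$ and with $|f(W)|=\eta_0/\Delta_n(\xi_0)\le C/|D_n|$. By \eqref{eq:dist}, $|f^{n+1}(W)|\ge\eta_0/(eK)$ and
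$$\max_W|Df^{n+1}|\le C|W||D_n|\le C|D_n|^{1/2}.$$
Now (U4) follows from Lemma~\ref{lem:closing}(b).

We fix such a set $E$ and put $u_n(a):=\log|D_n(a)|-n\lambda(a)$ for $a\in E$. In the next three lemmas the constants depend only on $E$. The first is a standard parameter distortion estimate, compare \cite{Ts}.

\begin{lema}\label{lem:window}
There is $\eta\in(0,1)$ with the following property. Let $n$ be a large good time for $a_0\in E$, and let $\omega:=B(a_0,\eta/|D_n(a_0)|)$. Then $|\log(D_n(a)/D_n(a_0))|\le1$ on $\omega$, and $\xi_n$ maps $\omega$ with bounded distortion onto a subinterval of $A_{a_0}$ of length at least $1/C$.
\end{lema}

\begin{proof}
Suppose that $|\log(D_i(a)/D_i(a_0))|\le1$ on $\omega$ for all $i\le j$, where $j<n$. Then (U1) gives $|\xi_i'|\le C|D_i(a_0)|$ on $\omega$, and so
$$|\xi_i(a)-\xi_i(a_0)|+|a-a_0|\le C\eta\,|D_i(a_0)|/|D_n(a_0)|.$$
Since $n$ is $K$-regular, we obtain
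$$\sum_{i\le j}\left|\frac{Df_a(\xi_i(a))}{Df_{a_0}(\xi_i(a_0))}-1\right|\le\frac{C\eta}{|D_n(a_0)|}\sum_{i\le j}\frac{|D_i(a_0)|}{\dc{\xi_i(a_0)}}\le C\eta.$$
For small $\eta$ the induction continues. It shows that $|D_j(a)/D_j(a_0)-1|$ and $|\xi_j(a)-\xi_j(a_0)|$ are at most $C\eta$ for all $j\le n$. Hence $|Q_n(a)-Q_n(a_0)|\le C\eta$. As $Q_n\to Q$ uniformly on $E$, the derivative $|\xi_n'|$ is comparable to $|D_n(a_0)|$ throughout $\omega$. The image lies in $A_{a_0}$ by (U2).
\end{proof}

\begin{lema}\label{lem:compare}
With the same notation, let $m:=\lfloor4\theta n\rfloor$. For $a\in\omega\cap E$ and $0\le j\le m$,
\begin{equation}\label{eq:compare}
\big|u_{n+j}(a)-u_n(a_0)-S_j^{a_0}(\xi_n(a))\big|\le C\sqrt n,
\end{equation}
where $S_j^{a_0}$ is the function $S_j$ for the map $f_{a_0}$.
\end{lema}

\begin{proof}
For $x\in I$ and $i\le m$ we have $|f_a^i(x)-f_{a_0}^i(x)|\le(2L)^i|a-a_0|\le e^{-\kappa n/2}$. So if the points $f_a^i(x)$, $i<m$, are at distance at least $e^{-2\theta n}$ from the critical set of $f_a$, then
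\begin{equation}\label{eq:same}
\big|\log|Df_a^j(x)|-\log|Df_{a_0}^j(x)|\big|\le1\quad\text{for all } j\le m.
\end{equation}
By (U3) there is $x\in J_0$ such that $|S_j^a(x)|+|S_j^{a_0}(x)|\le C\sqrt n$ for all $j\le m$. Its first $m$ iterates stay at distance $e^{-C\sqrt n}$ from the critical set, so \eqref{eq:same} applies to it. Taking $j=m$ gives $|\lambda(a)-\lambda(a_0)|\le C/\sqrt n$. By (U1), \eqref{eq:same} also applies to $x=\xi_n(a)$. These two facts and Lemma~\ref{lem:window} give \eqref{eq:compare}.
\end{proof}

\begin{lema}\label{lem:moment}
The function $U_n:=\max_{i\le n}|u_i|$ satisfies $\int_EU_n\,da\le C\sqrt n$.
\end{lema}

\begin{proof}
Let $N_k:=(1+\theta)^k$, and let $Y_k(a)$ be the oscillation of $u_i(a)$ over $N_k\le i\le N_{k+1}+1$. For large $k$, each $a_0\in E$ has a good time $n\in[N_{k-1},N_k]$, and then $n+m\ge N_{k+1}+1$. Lemmas~\ref{lem:window} and \ref{lem:compare} and (U3) give
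$$\int_{\omega\cap E}Y_k\,da\le C|\omega|\sqrt{N_k}.$$
Finitely many of these intervals $\omega$ cover $E$, with no point in more than two of them. So $\int_EY_k\,da\le C\sqrt{N_k}$. The lemma follows by summing over those $k$ with $N_k\le n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
It suffices to prove \eqref{eq:gap} for $c=c(a)$ and almost every $a\in E$. By Lemma~\ref{lem:moment}, the series $\sum_k2^{-k}U_{2^k}$ converges almost everywhere on $E$. So $u_n/n\to0$, which is the equality in \eqref{eq:gap}. By the same lemma and Fatou's Lemma, $\liminf U_n/\sqrt n<\infty$ almost everywhere on $E$.

Let $E':=\{a\in E:\lambda(a)\le2\lambda_m(a)\}$. By (U4),
\begin{equation}\label{eq:floor}
u_n(a)\ge-K'\quad\text{for all $a\in E'$ and all good times $n$ for $a$.}
\end{equation}
Suppose that $E'$ has positive measure, and let $a_0\in E'$ be a density point with $\liminf U_n(a_0)/\sqrt n<\infty$. By (U2) there are $C_0$ and arbitrarily large good times $n$ for $a_0$ with $u_n(a_0)\le C_0\sqrt n$. Apply Lemma~\ref{lem:fluct}(b) to $f_{a_0}$ and $J=\xi_n(\omega)$, with a large constant $R$. It shows that a proportion of $a\in\omega$, bounded below independently of $n$, satisfies
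$$S_j^{a_0}(\xi_n(a))\le-R\sqrt m\quad\text{for all } j\in[m/2,m].$$
If such an $a$ lies in $E$, then \eqref{eq:compare} gives $u_i(a)\le-\sqrt n$ for all $i\in[n+m/2,n+m]$. This interval contains a good time for $a$, because $(1+4\theta)/(1+2\theta)>1+\theta$. So $a\notin E'$ by \eqref{eq:floor}. This contradicts the choice of $a_0$ as a density point.
\end{proof}

\section{Extremal measures avoid the critical set}\label{sec:avoid}

We return to a single map $f\in\F$ with infinite critical orbits and a cycle of intervals $A$. The proof of the first proposition uses the bound and free periods of Benedicks and Carleson \cite{BC}, keeping track of the sharp exponent $\lambda_m$.

\begin{prop}\label{prop:min}
Suppose that $f$ is Collet-Eckmann and satisfies the conclusions of Proposition~\ref{prop:gap}. Then there is $\delta>0$ such that $V:=\{x\in A:\dc{x}<\delta\}$ satisfies
\begin{equation}\label{eq:coercive}
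\int_V\big|\log|Df|\big|\,d\nu\le C(\lambda(\nu)-\lambda_m)\quad\text{for all }\nu\in\M.
\end{equation}
Consequently, if $\lambda(\nu_k)\to\lambda_m$ then every weak$^*$ limit of $(\nu_k)$ is minimising. In particular minimising measures exist, and they give no mass to $V$.
\end{prop}

\begin{proof}
By \eqref{eq:gap} we can choose $\eps\in(0,1)$ and $\alpha>0$ such that $\lambda(1-\eps)/(2-\eps)>\lambda_m+2\alpha$. We take $\delta$ small; in particular $\log|Df|\le-1$ on $V$.

\emph{Bound blocks.} Let $x\in V\sm\crit$, let $c$ be the nearest critical point, and put $b:=\lfloor(2-\eps)\lambda^{-1}\log(1/\dc{x})\rfloor$. By \eqref{eq:gap} and slow recurrence, $\Delta_b(f(c))\le e^{(\lambda+o(1))b}$. Also $|f(x)-f(c)|\le Le^{-2\lambda b/(2-\eps)}$. So \eqref{eq:dist} applies, and for small $\delta$ we get
\begin{equation}\label{eq:bound}
|Df^{b+1}(x)|\ge C^{-1}\dc{x}\,|Df^b(f(c))|\ge e^{(\lambda_m+2\alpha)(b+1)}\ge\delta^{-\alpha/\lambda}e^{(\lambda_m+\alpha)(b+1)}.
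\end{equation}
We call $x,\dots,f^b(x)$ a bound block.

\emph{Free blocks.} Suppose that $x,\dots,f^{n-1}(x)\in A\sm V$ and $f^n(x)\in V$. We claim that for small $\delta$,
\begin{equation}\label{eq:free}
|Df^n(x)|\ge\delta^{\alpha/\lambda}e^{n\lambda_m}.
\end{equation}
Let $r:=\delta^{\eps'}$, where $\eps'>0$ is a small constant, and let $W_k$ be as in \eqref{eq:shrink}. Suppose that some $W_k$ contains a critical point $c$. Then $\delta\le|W_k|\le2\rho^k$, so $k\le C\log(1/\delta)$, and slow recurrence gives $\dc{f^k(c)}\ge\delta^{o(1)}$. But $\dc{f^k(c)}\le r+\delta$, a contradiction for small $\delta$. Hence $f^n$ maps $W_n$ diffeomorphically onto $B(f^n(x),r)$. Since $W_n$ is short, there is an interval $W\subset W_n\cap A$ with endpoint $x$ and $|f^n(W)|=r/2$. The Koebe Lemma and Lemma~\ref{lem:closing}(b) give $|Df^n(x)|\ge C^{-1}r^Ce^{n\lambda_m}$. This proves \eqref{eq:free} when $C\eps'<\alpha/\lambda$.

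It is enough to prove \eqref{eq:coercive} for an ergodic $\nu$ with $\nu(V)>0$. Cut the orbit of a $\nu$-typical point $x\in V$ into bound blocks alternating with (possibly empty) free blocks. Let $N$ be a time at which a bound block starts, and let $b_N$ be the total length of the earlier bound blocks. By \eqref{eq:bound} and \eqref{eq:free},
$$\log|Df^N(x)|\ge N\lambda_m+\alpha b_N.$$
All visits to $V$ occur in bound blocks. Over a bound block the values of $\log|Df|$ have positive sum and are at most $\log L$. So the sum of $|\log|Df||$ over the visits to $V$ before time $N$ is at most $b_N\log L$. Dividing by $N$ and letting $N\to\infty$ gives \eqref{eq:coercive}.

Finally, let $\lambda(\nu_k)\to\lambda_m$ and $\nu_k\to\nu$. Then $\nu(V)=0$, as $V$ is open in $A$. Choose a continuous function $\phi$ equal to $\log|Df|$ on $A\sm V$. By \eqref{eq:coercive}, $\lambda(\nu)=\int\phi\,d\nu=\lim\int\phi\,d\nu_k=\lambda_m$.
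\end{proof}

The corresponding statement for maximising measures needs no growth condition.

\begin{prop}\label{prop:max}
If $\lambda(\nu_k)\to\lambda_M$ then every weak$^*$ limit of $(\nu_k)$ is maximising. The supports of the maximising measures avoid a fixed neighbourhood of $\crit$.
\end{prop}

\begin{proof}
The first assertion holds because $\log|Df|$ is upper semicontinuous. For the same reason, $M_n:=\max_A|Df^n|$ satisfies $\frac1n\log M_n\to\lambda_M$. Note that $\lambda_M>0$. We claim that $K_n:=M_ne^{-n\lambda_M}$ is bounded.

If not, consider times $n$ with $K_n=\max_{j\le n}K_j$ and $K_n\to\infty$. By the chain rule,
$$\max_A|D^2f^n|\le L\sum_{j<n}M_{n-j-1}M_j^2\le LM_n^2\sum_{i\ge1}K_{i-1}e^{-i\lambda_M}\le CM_n^2.$$
So there is an interval $W\subset A$ of length $1/(2CM_n)$ on which $|Df^n|\ge M_n/2$. Its image has length at least $1/(4C)$. By exactness there is $m$, independent of $n$, such that $f^{n+m}(W)$ is a component of $A$.

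Let $F:=\bigcup_{j=1}^{m+q}f^j(\crit)$. Since critical orbits are infinite, $f^k(F)\cap F=\emptyset$ for some $k$. So there is $\eta>0$ such that, for large $n$, the interval $W':=f^i(W)$ is at distance at least $\eta$ from $F$ for $i=0$ or for $i=k$. For some $m'\in[m,m+q]$ we have $f^{n-i+m'}(W')\supset W'$, so $W'$ contains a fixed point $y$ of $f^{n-i+m'}$. The derivative of $f^{m'}$ at $f^{n-i}(y)$ is bounded below, because $y$ is $\eta$-far from the critical values of $f^{m'}$. Thus
$$e^{(n-i+m')\lambda_M}\ge|Df^{n-i+m'}(y)|\ge C^{-1}M_n,$$
which bounds $K_n$ and proves the claim.

Hence $w(x):=\sup_{n\ge0}e^{-n\lambda_M}|Df^n(x)|$ takes values in $[1,C]$. It satisfies $\log w\ge\log|Df|-\lambda_M+\log w\circ f$. For a maximising measure the two sides have the same integral, so they agree almost everywhere. Therefore $|Df|\ge1/C$ on its support.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
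The assertion on minimising and maximising measures follows from Propositions~\ref{prop:gap}, \ref{prop:min} and \ref{prop:max}. Let $\nu$ be an ergodic minimising or maximising measure, and let $\Lambda$ be given by Lemma~\ref{lem:markov}. On $\Lambda$, the potential $-t\log|Df|$ has a unique equilibrium state, and this measure has positive entropy \cite{Bow}. So the pressure on $\Lambda$ is strictly larger than $-t\lambda(\nu)$. Thus
\begin{equation}\label{eq:strict}
p(t)>\max\{-t\lambda_m,-t\lambda_M\}\quad\text{for all } t\in\R,
\end{equation}
and $(t^-,t^+)=\R$. By \cite[Theorem A]{PR}, $p$ is real analytic on $(t^-,t^+)$ and each $t$ in this interval has a unique equilibrium state. Finally $p$ is convex, and it is not affine because $\lambda_m<\lambda\le\lambda_M$. Being analytic, it is strictly convex.
\end{proof}

\section{Analytic continuation of Lyapunov exponents}\label{sec:monodromy}

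In this section we show that certain identities between derivatives cannot hold for all polynomials. Let $\Sh_d$ be the \emph{shift locus}, the set of complex polynomials of degree $d$ all of whose critical points escape to infinity. It is connected \cite{DP}, and its elements are uniformly expanding on their Julia sets.

A \emph{realisation} of a one-sided subshift $(X,\sigma)$ for a polynomial $g$ is a homeomorphism $z$ from $X$ onto a set on which $g$ is uniformly expanding, with $g\circ z=z\circ\sigma$. It extends uniquely to a family of realisations $z_g$ for nearby polynomials. These depend holomorphically on $g$, and they are H\"older continuous with locally uniform constants, see \cite{PU}. Within $\Sh_d$ a realisation can be continued along any path, and a holomorphic identity persists under continuation. The identities below are invariant under affine conjugacy, so we can normalise polynomials as we wish.

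For a backward orbit $\hat x=(x_{-j})_{j\ge0}$ in an expanding set of $g$, put
$$N(\hat x):=\sum_{j\ge1}\frac{D^2g(x_{-j})}{Dg(x_{-j})\,Dg^j(x_{-j})}.$$

\begin{lema}\label{lem:nondeg}
Let $g_0\in\Sh_d$. Neither of the following holds identically for $g$ near $g_0$:

\emph{(a)} $N(\hat x)=N(\hat x')$, for two backward orbits in the Julia set with $x_0=x_0'$ and $x_{-1}\ne x_{-1}'$;

\emph{(b)} $\rho_1^{2k_2}=\rho_2^{2k_1}$, for the multipliers $\rho_1,\rho_2$ of two distinct periodic orbits of periods $k_1,k_2$.
\end{lema}

\begin{proof}
We continue to $g(z)=z^d+b$ and let $b\to\infty$. Points of the Julia set then have modulus comparable to $|b|^{1/d}$. The first two terms of $N(\hat x)$ are
$$\frac{d-1}{d(x_0-b)}\quad\text{and}\quad\frac{(d-1)\,x_{-1}}{d^2(x_{-1}-b)(x_0-b)},$$
and the remainder is $O(|b|^{-3+2/d})$. So $|N(\hat x)-N(\hat x')|$ is comparable to $|b|^{-2+1/d}$, which proves (a). In (b), the periodic points are algebraic functions of $b$, and $\rho_1$ is not constant. So after further continuation $|\rho_1|<1$ on an open set. The identity would then give two distinct attracting cycles for a polynomial with one critical point, which is impossible.
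\end{proof}

The third identity is harder to exclude. Let $M$ be an infinite minimal subshift, realised for some $g_0\in\Sh_d$.

\begin{defi}
A \emph{distribution} on $M$ is a finitely additive real function $\D$ on the clopen subsets of $M$ such that $\D(M)=0$, $\D\circ\sigma^{-1}=\D$, and the sum of $|\D[w]|$ over the cylinders $[w]$ of length $n$ grows at most polynomially in $n$.
\end{defi}

If $\phi$ is H\"older and $s_w\in[w]$, the sums $\sum_{|w|=n}\D[w]\phi(s_w)$ converge exponentially fast to a limit $\D(\phi)$. We have $\D(\phi\circ\sigma)=\D(\phi)$ and $\D(1)=0$. Taking differentials with respect to $g$, we obtain a holomorphic one-form
$$\Theta_\D:=\D\big(d\log Dg(z_g)\big)$$
near $g_0$, which continues along with the realisation. We call a clopen set $B\subset M$ \emph{visible} if $\D(B)=0$ for every distribution $\D$ with $\Theta_\D\equiv0$.

\begin{prop}\label{prop:visible}
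For every invariant probability measure $\mu$ on $M$, there are visible sets of arbitrarily small positive $\mu$-measure.
\end{prop}

Note that $\mu$ has no atoms and has full support. The idea is to move a critical value around a small piece of $M$. Such loops were used by Blanchard, Devaney and Keen \cite{BDK} to produce automorphisms of the shift. For $d\ge3$ we find them in the shift locus, using the parameter puzzle of Branner and Hubbard \cite{BH}. For $d=2$ they have to cross the Mandelbrot set.

\begin{proof}[Proof of Proposition~\ref{prop:visible} for $d=2$]
Continue $M$ to $f_b(z)=z^2+b$ with $b<-2$, where the Julia set $J_b$ is real, and recode $M$ by the signs of the points along each orbit. A recoding does not change the class of distributions. Let $\prec$ be the order on sign sequences which comes from the real line. The least element $s^*$ of $M$ is not eventually periodic, and $\sigma^ks^*\succ s^*$ for $k\ge1$. By kneading theory, it is the itinerary of the critical value of a real quadratic map $f_*$.

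If $f_*$ is infinitely renormalisable, then $M$ factors onto the solenoidal attractor of $f_*$. So $M$ has cyclic clopen partitions with arbitrarily many elements. Each element is visible, by invariance and because $\D(M)=0$, and we are done.

Otherwise $0$ is interior to a cycle of intervals $A$ of $f_*$. Take a periodic orbit $O\subset A$, let $x_n$ be a point of $A\cap f_*^{-n}(O)$ nearest to $0$, and let $y$ be the itinerary of $f_*(x_n)$. For large $n$ the sequence $y$ is eventually periodic, and $\sigma^ky\succ y\succ s^*$ for all $k\ge1$. Moreover $y\to s^*$ as $n\to\infty$. So
$$B:=\{s\in M:s\prec y\}$$
is a clopen set of small positive measure. We show that it is visible, using standard facts on external rays \cite{DH}.

\emph{Step 1: the rays.} The sequence $y$ is the itinerary of the critical value for a real parameter $c>-2$, and this critical value is strictly preperiodic to a repelling cycle. It is the landing point of a conjugate pair of dynamical rays of angles $\pm\vartheta$, with $0<\vartheta<1/2$. The parameter rays $R^\pm$ of angles $\pm\vartheta$ land at $c$. The two dynamical rays bound a sector $S$ which meets the real line in $(-\infty,c)$. Since $f_c^k(c)>c$ for $k\ge1$, no angle $\pm2^k\vartheta$ with $k\ge1$ lies in $[\vartheta,1-\vartheta]$.

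Let $\mathcal W$ be the set of parameters outside the Mandelbrot set with external angle in $[\vartheta,1-\vartheta]$. For $b\in\mathcal W$, cut the plane along the dynamical ray from $b$ to $\infty$. Let $L_b$ be the branch of $\log(z-b)$ on the cut plane whose imaginary part tends to $0$ as $z\to+\infty$. The inverse branches $\pm\exp(L_b/2)$ label the points of $J_b$ by sign sequences. This labelling $s\mapsto z_b(s)$ is continuous in $b\in\mathcal W$, and for $b<-2$ it is the labelling by signs.

The closed dynamical rays of angles $\pm\vartheta$ move continuously for $b$ near $c$, and they land at the continuation of the preperiodic point $c$. So as $b\to c$ along $R^\pm$, the functions $L_b$ converge, locally uniformly near $J_c\sm\{c\}$, to the branches $L^\pm$ of $\log(z-c)$ cut along these two rays. Both branches are real on $(c,\infty)$, and
\begin{equation}\label{eq:jump}
L^--L^+=2\pi i\,1_S\quad\text{on } J_c\sm\{c\}.
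\end{equation}
In particular, for $b\in R^+$ near $c$ the common landing point has label $y$. For $b\in\mathcal W$ the two rays and their images never meet the critical point. Hence they move continuously over $\mathcal W$ and land at $z_b(y)$ throughout.

\emph{Step 2: continuing $M$ through $c$.} Let $K\subset J_c$ be the set of limits of points $z_{b_n}(s_n)$, where $b_n\to c$ along $R^+$ and $s_n\to s\in M$. It is compact and forward invariant. If such a limit belonged to the orbit of $c$, then by the convergence of $L_b$ the sequence $s$ would be a shift of $y$. This is impossible, since $M$ has no periodic points. So $K$ avoids the critical orbit, and it is expanding because $f_c$ is subhyperbolic. The branches $\pm\exp(L^+/2)$ label the points of $K$, and the set of labels is $M$. Continuation of $K$ to nearby $b\in R^+$ preserves labels. Therefore $z_b|_M$ extends to a holomorphic family of realisations near $c$. From there we continue it out along $R^-$, and from now on $z_b$ denotes this continuation when $b\in R^-$.

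For $s\in M$, the point $z_b(s)$ never meets the closed rays of angles $\pm\vartheta$ as $b$ moves from $(-\infty,-2)$ through $\mathcal W$ to $R^+$ and then to $c$. Hence $z_c(s)\in S$ if and only if $s\in B$.

\emph{Step 3: the period.} Suppose that $\Theta_\D\equiv0$. Since $z_b\circ\sigma-b=z_b^2$, the differential of $\D(L_b\circ z_b)$ is $2\Theta_\D$. So this function is constant on each of $R^+$ and $R^-$. For large $|b|$, the set $J_b$ lies in the disc of radius $2|b|^{1/2}$. This disc misses the cut, we have $|DL_b|\le2/|b|$ on it, and the inverse branches contract it by a factor $O(|b|^{-1/2})$. So the H\"older seminorm of $L_b\circ z_b$ tends to zero along both rays, and both constants are zero. Letting $b\to c$ gives $\D(L^+\circ z_c)=\D(L^-\circ z_c)=0$. By \eqref{eq:jump}, $\D(B)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:visible} for $d\ge3$]
Consider the polynomials
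$$g_b(z):=Rz^2(z-1)\cdots(z-d+2)+b,\qquad|b|\le2d.$$
Choose small disjoint discs $V_0,\dots,V_{d-2}$ around $0,\dots,d-2$ which contain no critical point other than $0$. Let $U$ be the disc about $0$ of radius $r\in(d,d+1)$. For large $R$ we have $g_b^{-1}(\overline U)\subset\bigcup V_k$ for all such $b$ and $r$. Then all points outside $U$ escape, and so do all critical points except possibly $0$. We choose $r$ so that $\bd U$ contains no critical value of any of the polynomials $b\mapsto g_b^n(b)$.

\emph{Step 1: positioning $M$.} Consider the polynomials $g$ of degree $d$, with ordered roots, such that $g^{-1}(\overline U)\subset U$ and $\overline U$ contains no critical value. Their Julia sets are coded by the $d$ components of $g^{-1}(U)$, that is, by the roots. They form a connected set: one can multiply $g$ by a large constant and then move its roots freely in $U$. This set contains $g_b$ when $r<|b|\le2d$. So we can code $M$ by $d$ symbols, and continue it to such a $g_b$ in such a way that any two prescribed symbols $i,j$ correspond to the two roots in $V_0$.

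As $M$ is infinite, there is a symbol $k$ such that the factor of $M$ which records only the occurrences of $k$ is infinite. Choose a symbol $i\ne k$ which occurs in $M$, and choose $j\notin\{i,k\}$. Then there is $s^*\in M$ with $z_b(s^*)\in V_0$. Moreover, the itineraries through $V_0,\dots,V_{d-2}$ define an infinite minimal factor of $M$. So the $\mu$-measure of the set of points with a given such itinerary of length $n$ tends to zero, uniformly, as $n\to\infty$.

\emph{Step 2: the loops.} Call the components of $g_b^{-n}(U)$ \emph{pieces of depth $n$}, and the components of $\{b\in U:g_b^n(b)\in U\}$ \emph{parameter pieces of depth $n$}. The parameter pieces of depth $n+1$ are Jordan discs with disjoint closures, compactly contained in those of depth $n$. Let $\Delta$ be a parameter piece of depth $n$. For $b\in\Delta$, no critical value of $g_b^{n+1}$ lies on $\bd U$. So the pieces of depth $n+1$ are Jordan discs which move continuously over $\Delta$. Likewise, those of depth $n$ move continuously over $\overline\Delta$. One of the latter, $P(b)$, contains $b$ for all $b\in\Delta$. As $b$ runs around $\bd\Delta$, the point $g_b^n(b)$ winds positively around $\bd U$. Hence $b\in\bd P(b)$ winds $w\ge1$ times around $P(b)$.

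Let $P'(b)\subset P(b)$ be any piece of depth $n+1$, and choose $\zeta(b)\in P'(b)$ continuously. Then $b-\zeta(b)$ has winding number $w$ along a curve close to $\bd\Delta$, so it vanishes somewhere in $\Delta$. Thus there is a parameter piece $\Delta'\subset\Delta$ of depth $n+1$ on which $b\in P'(b)$. We can join $\bd\Delta$ to $\bd\Delta'$ by a path in $\Delta$ which avoids the parameter pieces of depth $n+1$. This path lies in the shift locus, and along it each point of the Julia set stays in the same moving piece of depth $n+1$.

By induction, for every $n$ we can therefore continue $M$ to the boundary of a parameter piece $\Delta$ of depth $n$ in such a way that $z_b(\sigma s^*)\in P(b)$. The clopen set
$$B:=\{s\in M:z_b(s)\in V_0,\ z_b(\sigma s)\in P(b)\}$$
does not change as $b$ runs around $\bd\Delta$. It contains $s^*$, and by Step 1 its measure is small when $n$ is large.

\emph{Step 3: the period.} For $b\in\bd\Delta$, each piece of depth $n+1$ is mapped univalently onto a piece of depth $n$. So the points of the Julia set are determined by their itineraries through the pieces of depth $n+1$. Going around $\bd\Delta$ permutes these finitely many pieces. Hence after some number $k$ of turns, every point $z_b(s)$ has described a closed curve.

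The winding number of $z_b(\sigma s)-b$ along this curve is $kw$ if $z_b(\sigma s)\in P(b)$. Otherwise it is zero, because the other pieces of depth $n$ do not contain $b$ for any $b\in\overline\Delta$. On $V_0$, the functions $g_b(z)-b$ and $Dg_b(z)$ are non-vanishing multiples of $z^2$ and $z$ respectively. On the other discs $V_k$, the derivative $Dg_b$, which is independent of $b$, does not vanish. So the winding number of $Dg_b(z_b(s))$ is $kw/2$ for $s\in B$ and zero for $s\notin B$. Therefore $\oint\Theta_\D=\pi ikw\,\D(B)$, and $B$ is visible.
\end{proof}

\section{Ground states of hyperbolic sets are periodic}\label{sec:periodic}

\begin{teo}\label{thm:markov}
There is a set $Z_d\subset\Pol_d$ of Hausdorff dimension at most $d-2$ such that every $f\in\Pol_d\sm Z_d$ in the closure of $\Sh_d$ has the following properties.

\emph{(a)} The critical points are simple and their orbits are infinite.

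\emph{(b)} Distinct real repelling periodic orbits have distinct Lyapunov exponents.

\emph{(c)} If an ergodic measure minimises or maximises the Lyapunov exponent among the invariant measures on a Markov set, then it is periodic.
\end{teo}

We first put into $Z_d$ the countably many proper algebraic subsets on which there is a multiple critical point, or a relation $f^i(c)=f^j(c')$ with $c,c'$ critical and $(i,c)\ne(j,c')$. This gives (a). The rest of $Z_d$ comes from the next lemma.

Let $\Omega\subset\C^{d-1}$ be a ball with real centre. A bounded family of holomorphic functions on $\Omega$, real at real points, will be called \emph{thin} if for some $\rho<1$ and all $n$ it can be covered by $e^{o(n)}$ sets of diameter $O(\rho^n)$ in the supremum norm.

\begin{lema}\label{lem:thin}
The real zeros of those members of a thin family which do not vanish identically form a set of Hausdorff dimension at most $d-2$.
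\end{lema}

\begin{proof}
Each such zero is a zero of some partial derivative, of order at least $0$, whose gradient does not vanish there. By Cauchy's estimates, the partial derivatives of a given order form a thin family on any smaller ball. Taking countable unions, it is therefore enough to consider the zeros, in a small cube, of those members $F$ of a thin family which satisfy $|\bd_iF|\ge\eta$ on that cube. Pick one such $F$ from each covering set which contains one. The zeros of the other members of this covering set lie in $\{|F|\le C\rho^n\}$, which within the cube is covered by $O(\rho^{-n(d-2)})$ balls of radius $\rho^n$. As there are $e^{o(n)}$ covering sets, the lemma follows.
\end{proof}

Fix a transitive subshift of finite type $\Sigma$, a ball $\Omega$ in the complexification of $\Pol_d$ which meets $\Sh_d$, and a holomorphic family of realisations $z_g$ of $\Sigma$ over a neighbourhood of $\overline\Omega$. We assume that for real $f\in\overline\Omega$ the set $\Lambda=z_f(\Sigma)$ is a Markov set with itineraries $\Sigma$. We also assume that for these $f$ the critical points are simple and the points $f^j(c)$, with $c$ critical and $0\le j\le3$, are distinct. Countably many such data cover all the pairs $(f,\Lambda)$ we need to consider.

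Fix a sign and let $\phi:=\pm\log|Df|$. Let $\beta=\beta(f)$ be the maximum of $\int\phi\,d\nu$ over the invariant probability measures on $\Lambda$, and call the measures attaining it \emph{optimal}. By Ma\~n\'e's Lemma \cite{Bou2,CLT} there is a H\"older function $u$ on $\Lambda$ with
\begin{equation}\label{eq:mane}
\phi-\beta\le u\circ f-u.
\end{equation}
Equality holds on the support $K$ of any optimal measure.

Let $\hat x$ be a backward orbit in $\Lambda$ of a point $x$. The inverse branches along $\hat x$ are uniformly contracting on a complex disc about $x$ of fixed radius. Denote them by $y\mapsto y_{-j}$. Since $\Sigma$ is of finite type, they map points of $\Lambda$ into $\Lambda$ if this radius is small. The function
$$h_{\hat x}(y):=\sum_{j\ge1}\big(\phi(y_{-j})-\phi(x_{-j})\big)$$
is real analytic, depends continuously on $\hat x$, and has $Dh_{\hat x}(x)=\pm N(\hat x)$. Summing \eqref{eq:mane} along the two backward orbits gives
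\begin{equation}\label{eq:monotone}
u(y)-u(x)\ge h_{\hat x}(y)\quad\text{if $\hat x$ lies in $K$ and $y\in\Lambda$ is near $x$,}
\end{equation}
with equality if all the $y_{-j}$ lie in $K$.

The next lemma is the analogue for Markov sets of a theorem of R.~Gao and Shen on circle maps \cite{RGS}.

\begin{lema}\label{lem:zeroent}
For every real $f\in\overline\Omega$, all optimal measures have zero entropy.
\end{lema}

\begin{proof}
Suppose that an ergodic optimal measure has positive entropy, and pass to its natural extension. The conditional law of the present point $x$ given the past symbols has no atoms. So almost surely $x$ is a limit from the right of points $y$ whose backward orbit with the same symbols lies in $K$. On the other hand, with positive probability $x$ does not determine the preceding symbol. So some point $x$ has two backward orbits $\hat x,\hat x'$ in $K$, both with this accumulation property, such that $x_{-1}\ne x_{-1}'$. By \eqref{eq:monotone}, each of the inequalities $h_{\hat x}\ge h_{\hat x'}$ and $h_{\hat x}\le h_{\hat x'}$ holds at points tending to $x$ from the right. By analyticity, $h_{\hat x}\equiv h_{\hat x'}$.

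The linearising coordinate $y\mapsto\lim_nDf^n(x_{-n})(y_{-n}-x_{-n})$ has derivative $\exp(\mp h_{\hat x})$. Let $\Psi_{\hat x}$ be its local inverse, so that $\Psi_{\hat x}=\Psi_{\hat x'}$. If $\hat x_{-n}$ denotes the part of $\hat x$ which starts at $x_{-n}$, then
$$\Psi_{\hat x}(\zeta)=f^n\big(\Psi_{\hat x_{-n}}(\zeta/Df^n(x_{-n}))\big).$$
This formula extends all these functions to $\C$. With $n=3$ it gives non-constant entire functions $\Psi_1,\Psi_2$ with $f^3\circ\Psi_1=f^3\circ\Psi_2$ and $f^2\circ\Psi_1\not\equiv f^2\circ\Psi_2$. So $(\Psi_1,\Psi_2)$ maps $\C$ into the plane curve
$$\frac{f^3(z)-f^3(w)}{f^2(z)-f^2(w)}=0.$$

This curve is smooth. Indeed, at a singular point of $f^3(z)=f^3(w)$, both $z$ and $w$ are critical points of $f^3$. By our assumption on the critical orbits they are simple, and $f^k(z)=f^k(w)$ for some $k\le2$. So the numerator vanishes there to order exactly two, and the denominator vanishes too. The curve also meets the line at infinity transversally. It has degree $d^3-d^2\ge4$, hence genus at least three. This contradicts Picard's Theorem.
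\end{proof}

Let $I_1,I_2,\dots$ be the laps of $f$, from left to right. The following property is a version of the Sturmian-like property of \cite{GSZ}.

\begin{lema}\label{lem:twist}
Outside a set of real $f\in\Omega$ of dimension at most $d-2$, the support $K$ of every optimal measure has the following property.
\begin{itemize}
\item[(T)] No point is accumulated from the same side by two of the sets $f(K\cap I_i)$.
\end{itemize}
\end{lema}

\begin{proof}
For an integer $R$, let $Y_R$ be the set of pairs $(f,s)$, with $f\in\overline\Omega$ real and $s\in\Sigma$, such that the sum of $\phi-\beta(f)$ over every segment of the orbit of $z_f(s)$ is at least $-R$. This set is compact and invariant under ${\rm id}\times\sigma$. An ergodic measure on it lies over a single $f$ and is optimal. By Lemma~\ref{lem:zeroent} and the Variational Principle, $Y_R$ has zero topological entropy. So its projection $X_R\subset\Sigma$ has $e^{o(n)}$ words of length $n$. By \eqref{eq:mane}, the support of every optimal measure is coded by a subset of some $X_R$.

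Consider the functions $g\mapsto N(\hat x)-N(\hat x')$, where $\hat x,\hat x'$ are backward orbits coded in $X_R$ with $x_0=x_0'$ and $x_{-1}\ne x_{-1}'$. Each is determined up to $O(\rho^n)$ by the symbols of the two orbits at times $-n,\dots,n$. So they form a thin family. By Lemma~\ref{lem:nondeg}(a) none vanishes identically. Using Lemma~\ref{lem:thin}, we discard all their zeros, for all $R$.

Suppose that (T) fails at $x$, say from the right. Since $f(K)=K$, there are backward orbits $\hat y_k\to\hat x$ and $\hat y_k'\to\hat x'$ in $K$, whose starting points $y_k,y_k'>x$ tend to $x$, and with $x_{-1}\ne x_{-1}'$. By \eqref{eq:monotone},
$$h_{\hat x'}(y_k)\le u(y_k)-u(x)\le-h_{\hat y_k}(x).$$
Dividing by $y_k-x$ and letting $k\to\infty$ gives $Dh_{\hat x'}(x)\le Dh_{\hat x}(x)$. By symmetry we have equality, so $f$ was discarded.
\end{proof}

\begin{lema}\label{lem:noper}
If the support $K$ of a non-atomic invariant probability measure $\nu$ on $\Lambda$ satisfies \emph{(T)}, then it contains no periodic point.
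\end{lema}

\begin{proof}
Let $x\in K$ satisfy $f^k(x)=x$ and $Df^k(x)>1$. Then $K$ accumulates at $x$ from at least one side. Let $J$ be a short open interval on that side with endpoint $x$, and let $J'\subset J$ be the component of $f^{-k}(J)$ adjacent to $x$. Applying (T) at each point of the orbit of $x$ shows that $K\cap f^{-k}(J)\subset J'$. So $\nu(J)=\nu(J')$. Repeating this gives $\nu(J)=0$, which is impossible since $J$ meets $K$.
\end{proof}

Now let $M\subset\Lambda$ be an infinite minimal set satisfying (T), which we identify with its coding, and let $\mu$ be an invariant probability measure on $M$. By (T) and compactness, finitely many points cut $\R$ into open intervals $J_1<\dots<J_k$, each of which meets at most one of the sets $f(M\cap I_i)$. Choose $i(j)$ so that $J_j$ meets no such set with $i\ne i(j)$. We call $(k,i(\cdot))$ the \emph{type} of $M$, and put $l:=(\mu(J_1),\dots,\mu(J_k))$. The next lemma expresses the fact that $(M,\mu)$ is an interval exchange, possibly with flips, with lengths $l$.

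\begin{lema}\label{lem:iet}
The subshift $M$ has at most $Cn$ words of length $n$. For every word $w$ of length $n$ we have $\mu[w]=a_w\cdot l$, where $a_w\in\Z^k$ and $|a_w|\le Cn$. The collection $(a_w)_{|w|=n}$ can be chosen from a list of at most $Cn^C$ possibilities. The constant and the list depend only on the type.
\end{lema}

\begin{proof}
The cylinders of length $n$ in $M$ have disjoint convex hulls. If a word can be extended to the left in two ways, then its hull contains one of the $k-1$ cut points. So the number of words increases by at most $dk$ at each step.

We use the coordinate $H(x):=\mu((-\infty,x])$. Divide $[0,1]$ into consecutive intervals of lengths $l_1,\dots,l_k$. Let $\Phi_i(\tau)$ be the length of the part of $[0,\tau]$ covered by those with $i(j)=i$. By invariance, and as $\mu$ has no atoms,
$$\mu\{y\in I_i:f(y)\le x\}=\Phi_i(H(x)).$$
So if the cylinder $[w]$ corresponds to an interval with endpoints $\tau,\tau'$, then $[iw]$ corresponds to the possibly degenerate interval with endpoints $T_i(\tau),T_i(\tau')$. Here
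$$T_i(\tau):=\sum_{i'<i}\Phi_{i'}(1)+\Phi_i(\tau)\quad\text{or}\quad T_i(\tau):=\sum_{i'\le i}\Phi_{i'}(1)-\Phi_i(\tau),$$
according as $f$ is increasing or decreasing on $I_i$. Thus $T_i(\tau)=\eps\tau+a\cdot l$, where $\eps\in\{0,\pm1\}$ and the bounded vector $a\in\Z^k$ are determined by the position of $\tau$ among the partial sums of $l$.

Starting from $0$ and $1=\sum l_j$, we obtain $\mu[w]=a_w\cdot l$ with $|a_w|\le Cn$. Moreover, all the $a_w$ with $|w|=n$ are determined by the signs of the forms $a\cdot l$ with $a\in\Z^k$ and $|a|\le Cn$. There are $O(n^k)$ such forms, and $m$ hyperplanes divide $\R^k$ into $O(m^k)$ faces. So there are $O(n^{k^2})$ sign patterns.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:markov}]
Two real repelling periodic orbits have the same exponent exactly when $\rho_1^{2k_2}=\rho_2^{2k_1}$. So (b) follows from Lemmas~\ref{lem:nondeg}(b) and \ref{lem:thin}, applied to countably many single functions.

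For (c), suppose that $f\in\Omega$ satisfies the conclusion of Lemma~\ref{lem:twist} and has a non-periodic ergodic optimal measure. By Lemma~\ref{lem:noper} its support contains an infinite minimal set $M$. Let $\mu$ and $l$ be as above. By Lemma~\ref{lem:iet}, the measures of clopen sets lie in the finitely generated group $\sum_j\Z l_j$. The rational elements of this group form a discrete subgroup. So Proposition~\ref{prop:visible}, applied at a point of $\Omega\cap\Sh_d$, gives a visible set $B$ with $\mu(B)$ irrational.

Choose a $\Q$-linear map $\ell:\R\to\Q$ with $\ell(1)=0$ and $\ell(\mu(B))\ne0$. Put
$$\D:=\ell\circ\mu,\qquad v:=(\ell(l_1),\dots,\ell(l_k))\in\Q^k.$$
Then $\D$ is finitely additive and invariant, and $\D(M)=0$. Also $\D[w]=a_w\cdot v$, so $\sum_{|w|=n}|\D[w]|\le Cn^2|v|$. Thus $\D$ is a distribution. Let $F$ be the holomorphic extension to $\Omega$ of the real function $g\mapsto\D(\log|Dg(z_g)|)$. Since equality holds in \eqref{eq:mane} on $M$, we have
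$$F(f)=\pm\D(\beta+u\circ f-u)=0.$$
On the other hand $dF=\Theta_\D\not\equiv0$, because $B$ is visible and $\D(B)\ne0$.

There are countably many choices for the type of $M$ and the vector $v$. Fix them. Then $F$ is uniformly bounded, and it is determined up to an exponentially small error by the values of $\D$ on the cylinders of length $n$. By Lemma~\ref{lem:iet} there are polynomially many possibilities for these values. So the functions $F$ which arise form a thin family, and Lemma~\ref{lem:thin} completes the proof.
\end{proof}

\section{Proof of Theorems~\ref{thm:quad}, \ref{thm:poly} and \ref{thm:max}}\label{sec:proofs}

We use Levin's transversality theorem \cite[Theorem 1]{Lev} in the following form. Let $f\in\CE_d$ have simple critical points $c_1,\dots,c_{d-1}$. For each $i$, the sum in \eqref{eq:transv} defines a linear form $Q^i$ on the tangent space to $\Pol_d$ at $f$. Then these $d-1$ forms are linearly independent.

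\begin{lema}\label{lem:closure}
If $f\in\CE_d$ has simple critical points and slowly recurrent critical values, then $f$ lies in the closure of $\Sh_d$.
\end{lema}

\begin{proof}
As a complex polynomial, $f$ is Collet-Eckmann and all its critical points lie in the Julia set. So the basin of infinity is dense, and \eqref{eq:shrink} holds along every real bounded orbit \cite{GSm,PRS}. Hence the proof of Lemma~\ref{lem:regular} applies to each critical value.

For large $T$, let $n_i(T)$ be the first $n$ with $|Df^n(f(c_i))|\ge e^T$. Then $n_i(T)\le CT$, and $n_i$ takes each value on a set of length at most $\log L$. Taking $\theta$ small in Lemma~\ref{lem:regular}, we find $K$ and arbitrarily large $T$ such that $n_i(T)$ is $K$-regular for $f(c_i)$ for every $i$.

For these $T$, let $\Xi_T(v)$ be the vector with coordinates $g^{n_i(T)+1}(c_i(g))$, where $g=f+e^{-T}v$. The induction in Lemma~\ref{lem:window} is also valid for complex parameters. It shows that the maps $\Xi_T$ are uniformly bounded on a fixed ball in $\C^{d-1}$. The $i$-th row of $D\Xi_T(0)$ is $Q^i+o(1)$ times a number of modulus between $1$ and $L$. So a subsequence converges to a map which is invertible near $0$. Along this subsequence the images contain a fixed open set, and hence a fixed point all of whose coordinates escape under $f$. They also escape under polynomials close to $f$. This gives polynomials in $\Sh_d$ converging to $f$.
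\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
The set $Z_d$ has measure zero, so let $f\in\CE_d\sm Z_d$. All periodic orbits of $f$ are repelling. The real points with bounded orbits form an interval whose endpoints are preperiodic, and so are not critical values. Hence a slightly smaller interval $I$ is mapped into its own interior. Polynomials with only real critical points have negative Schwarzian derivative, so all the real polynomials near $f$ restrict to maps of $I$ in $\F$.

Fix a countable dense set of directions in $\Pol_d$. By Levin's theorem, each $f\in\CE_d\sm Z_d$ is a transversal parameter on the line through it in one of these directions. By Fubini's Theorem, the conclusions of Proposition~\ref{prop:gap} hold for almost every $f\in\CE_d$. Let $A$ be a cycle of intervals of such an $f$. By Section~\ref{sec:avoid}, it has no phase transitions, and it carries minimising and maximising measures, whose supports avoid $\crit$.

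By Lemma~\ref{lem:closure}, Theorem~\ref{thm:markov} applies to $f$. An ergodic minimising or maximising measure lies on a Markov set in $A$ by Lemma~\ref{lem:markov}, so it is periodic by part (c) of that theorem. Part (b) and the ergodic decomposition give the uniqueness of $\mu_m$ and $\mu_M$.

Finally, \eqref{eq:strict} gives $\lambda(\mu_t)\le\lambda_m+h_{top}(f)/t$ for $t>0$, and $\lambda(\mu_t)\ge\lambda_M-h_{top}(f)/|t|$ for $t<0$. By Propositions~\ref{prop:min} and \ref{prop:max}, $\mu_t\to\mu_m$ as $t\to+\infty$ and $\mu_t\to\mu_M$ as $t\to-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
By the theorems of Lyubich \cite{Ly2} and Avila and Moreira \cite{AM1}, for almost every $c\in[-2,1/4]$ the map $f_c$ has an attracting periodic orbit or is Collet-Eckmann. In the second case it is at most finitely renormalisable, so it has exactly one cycle of intervals provided that its critical orbit is infinite. The result follows from Theorem~\ref{thm:poly}.
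\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Let $Z:=\{c:f_c\in Z_2\}$. A cycle of intervals contains the critical point, so a map $f_c$ with such a cycle has no attracting periodic orbit. By the density of hyperbolicity in the real quadratic family \cite{GSw,Ly1}, $c$ is not interior to the Mandelbrot set. So $f_c$ lies in the closure of $\Sh_2$. For $c\notin Z$, Proposition~\ref{prop:max}, Lemma~\ref{lem:markov} and Theorem~\ref{thm:markov} show as above that the maximising measure is unique and periodic. The equilibrium states $\mu_t$ exist and are unique for $t<0$ by \cite{IT,PR}, and they converge to this measure by Proposition~\ref{prop:max}.
\end{proof}

\section{Remarks on the Lyapunov spectrum and the hypotheses}\label{sec:remarks}

\subsection{The Lyapunov spectrum}
For the maps in Theorems~\ref{thm:quad} and \ref{thm:poly}, upper semicontinuity of entropy gives $h(\mu_t)\to0$ as $t\to\pm\infty$. So the graph of $p$ is asymptotic to the lines $-\lambda_mt$ and $-\lambda_Mt$, and touches neither. By \cite{GPR}, for $\alpha\in(\lambda_m,\lambda_M)$ the set of points of $A$ with Lyapunov exponent $\alpha$ has Hausdorff dimension $\alpha^{-1}\inf_t(p(t)+t\alpha)$. For these maps this spectrum is therefore real analytic on the whole of $(\lambda_m,\lambda_M)$, and it tends to zero at both ends.

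\subsection{The exceptional sets}
The examples of \cite{CR1,CR2} show that `almost every' cannot be replaced by `every' in Theorems~\ref{thm:quad}--\ref{thm:smooth}, even among Collet-Eckmann maps. For $d\ge3$ we do not prove that the Collet-Eckmann condition is itself typical among polynomial interval maps without attracting cycles. This is why it is a hypothesis in Theorem~\ref{thm:poly}. For general smooth families we make no claim about the periodicity of ground states, since Sections~\ref{sec:monodromy} and \ref{sec:periodic} use the global structure of the space of polynomials.

\begin{thebibliography}{HHJL}

\bibitem[AM1]{AM1} A.\ Avila, C.\ G.\ Moreira, \emph{Statistical properties of unimodal maps: the quadratic family}, Ann. of Math. \textbf{161} (2005), 831--881.

\bibitem[AM2]{AM2} A.\ Avila, C.\ G.\ Moreira, \emph{Statistical properties of unimodal maps: physical measures, periodic orbits and pathological laminations}, Publ. Math. IH\'ES \textbf{101} (2005), 1--67.

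\bibitem[BC]{BC} M.\ Benedicks, L.\ Carleson, \emph{On iterations of $1-ax^2$ on $(-1,1)$}, Ann. of Math. \textbf{122} (1985), 1--25.

\bibitem[BDK]{BDK} P.\ Blanchard, R.\ Devaney, L.\ Keen, \emph{The dynamics of complex polynomials and automorphisms of the shift}, Invent. Math. \textbf{104} (1991), 545--580.

\bibitem[Bo1]{Bou} T.\ Bousch, \emph{Le poisson n'a pas d'ar\^etes}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{36} (2000), 489--508.

\bibitem[Bo2]{Bou2} T.\ Bousch, \emph{La condition de Walters}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001), 287--311.

\bibitem[Bow]{Bow} R.\ Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem[BH]{BH} B.\ Branner, J.\ H.\ Hubbard, \emph{The iteration of cubic polynomials, Part II: patterns and parapatterns}, Acta Math. \textbf{169} (1992), 229--325.

\bibitem[C]{Con} G.\ Contreras, \emph{Ground states are generically a periodic orbit}, Invent. Math. \textbf{205} (2016), 383--412.

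\bibitem[CLT]{CLT} G.\ Contreras, A.\ Lopes, Ph.\ Thieullen, \emph{Lyapunov minimizing measures for expanding maps of the circle}, Ergodic Theory Dynam. Systems \textbf{21} (2001), 1379--1409.

\bibitem[CR1]{CR1} D.\ Coronel, J.\ Rivera-Letelier, \emph{Low-temperature phase transitions in the quadratic family}, Adv. Math. \textbf{248} (2013), 453--494.

\bibitem[CR2]{CR2} D.\ Coronel, J.\ Rivera-Letelier, \emph{High-order phase transitions in the quadratic family}, J. Eur. Math. Soc. \textbf{17} (2015), 2725--2761.

\bibitem[CR3]{CR3} D.\ Coronel, J.\ Rivera-Letelier, \emph{Robust sensitive dependence of geometric Gibbs states for analytic families of quadratic maps}, arXiv:1708.03965.

\bibitem[DP]{DP} L.\ DeMarco, K.\ Pilgrim, \emph{Polynomial basins of infinity}, Geom. Funct. Anal. \textbf{21} (2011), 920--950.

\bibitem[DH]{DH} A.\ Douady, J.\ H.\ Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes}, Publ. Math. d'Orsay, 1984--85.

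\bibitem[BGS]{BGS} B.\ Gao, W.\ Shen, \emph{Summability implies Collet-Eckmann almost surely}, Ergodic Theory Dynam. Systems \textbf{34} (2014), 1184--1209. Numbering as in arXiv:1111.3720.

\bibitem[RGS]{RGS} R.\ Gao, W.\ Shen, \emph{Low complexity of optimizing measures over an expanding circle map}, arXiv preprint, 2022.

\bibitem[GSZ]{GSZ} R.\ Gao, W.\ Shen, R.\ Zhang, \emph{Typicality of periodic optimization over an expanding circle map}, arXiv:2501.10949.

\bibitem[GPR]{GPR} K.\ Gelfert, F.\ Przytycki, M.\ Rams, \emph{Lyapunov spectrum for multimodal maps}, Ergodic Theory Dynam. Systems \textbf{36} (2016), 1441--1493.

\bibitem[GSm]{GSm} J.\ Graczyk, S.\ Smirnov, \emph{Collet, Eckmann and H\"older}, Invent. Math. \textbf{133} (1998), 69--96.

\bibitem[GSw]{GSw} J.\ Graczyk, G.\ \'Swi\c atek, \emph{Generic hyperbolicity in the logistic family}, Ann. of Math. \textbf{146} (1997), 1--52.

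\bibitem[HH]{HH} P.\ Hall, C.\ C.\ Heyde, \emph{Martingale limit theory and its application}, Academic Press, 1980.

\bibitem[HHJL]{HHJL} Z.\ Hao, Y.\ Huang, O.\ Jenkinson, Z.\ Li, \emph{Joint typical periodic optimization: systems with stable hyperbolicity}, arXiv:2605.01550.

\bibitem[HKL]{HKL} Z.\ Hao, I.\ Koval, Z.\ Li, \emph{Prevalence of the periodicity of maximizing measures}, arXiv:2611.34744.

\bibitem[HO]{HO} B.\ Hunt, E.\ Ott, \emph{Optimal periodic orbits of chaotic systems}, Phys. Rev. Lett. \textbf{76} (1996), 2254--2257.

\bibitem[IT]{IT} G.\ Iommi, M.\ Todd, \emph{Natural equilibrium states for multimodal maps}, Comm. Math. Phys. \textbf{300} (2010), 65--94; arXiv:0907.2406.

\bibitem[Le]{Lev} G.\ Levin, \emph{Perturbations of weakly expanding critical orbits}, in: Frontiers in complex dynamics, Princeton Univ. Press, 2014; arXiv:1111.6270.

\bibitem[Ly1]{Ly1} M.\ Lyubich, \emph{Dynamics of quadratic polynomials, I--II}, Acta Math. \textbf{178} (1997), 185--297.

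\bibitem[Ly2]{Ly2} M.\ Lyubich, \emph{Almost every real quadratic map is either regular or stochastic}, Ann. of Math. \textbf{156} (2002), 1--78.

\bibitem[MaS]{MS} N.\ Makarov, S.\ Smirnov, \emph{On thermodynamics of rational maps II: non-recurrent maps}, J. London Math. Soc. \textbf{67} (2003), 417--432.

\bibitem[MvS]{dMvS} W.\ de Melo, S.\ van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem[NS]{NS} T.\ Nowicki, D.\ Sands, \emph{Non-uniform hyperbolicity and universal bounds for S-unimodal maps}, Invent. Math. \textbf{132} (1998), 633--680.

\bibitem[P]{Prz} F.\ Przytycki, \emph{Lyapunov characteristic exponents are nonnegative}, Proc. Amer. Math. Soc. \textbf{119} (1993), 309--317.

\bibitem[PR]{PR} F.\ Przytycki, J.\ Rivera-Letelier, \emph{Geometric pressure for multimodal maps of the interval}, Mem. Amer. Math. Soc. \textbf{259} (2019), no. 1246.

\bibitem[PRS]{PRS} F.\ Przytycki, J.\ Rivera-Letelier, S.\ Smirnov, \emph{Equivalence and topological invariance of conditions for non-uniform hyperbolicity in the iteration of rational maps}, Invent. Math. \textbf{151} (2003), 29--63.

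\bibitem[PU]{PU} F.\ Przytycki, M.\ Urba\'nski, \emph{Conformal fractals: ergodic theory methods}, Cambridge Univ. Press, 2010.

\bibitem[R]{RL} J.\ Rivera-Letelier, \emph{Asymptotic expansion of smooth interval maps}, Ast\'erisque \textbf{416} (2020), 33--63.

\bibitem[RS]{RS} J.\ Rivera-Letelier, W.\ Shen, \emph{Statistical properties of one-dimensional maps under weak hyperbolicity assumptions}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014), 1027--1083.

\bibitem[T]{Ts} M.\ Tsujii, \emph{Positive Lyapunov exponents in families of one dimensional dynamical systems}, Invent. Math. \textbf{111} (1993), 113--137.

\end{thebibliography}

\end{document}
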